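# Convergence of relaxation and Lagrange-projection schemes for the isentropic Euler equations with finite-energy data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the convergence of finite volume schemes based on the Suliciu relaxation solver for the one-dimensional isentropic Euler equations. The result covers the Godunov-type (HLLC) scheme and the Lagrange-projection scheme with an explicit or an implicit acoustic step. These schemes dissipate energy, but they do not preserve the invariant regions on which the classical convergence theory rests. For every adiabatic exponent $\gamma>1$ and all data of finite mass and energy, a subsequence of the numerical solutions converges almost everywhere to a weak solution that satisfies the local energy inequality. No bound on the numerical solution is assumed, and vacuum is allowed. The relaxation parameter must be comparable to the local impedance of the gas, as it is for the two-shock solver of Dukowicz.

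**Keywords** Lagrange-projection · Suliciu relaxation · HLLC scheme · compensated compactness · vacuum · isentropic Euler equations

**Mathematics Subject Classification** 65M12 · 65M08 · 35L65

## 1 Introduction

Approximate Riemann solvers obtained by relaxing the pressure are a standard tool in gas dynamics. They give the HLLC scheme [3,18] and the acoustic step of Lagrange-projection methods [7,17]. They are cheap, they keep the density nonnegative, and they satisfy a discrete energy inequality. This work asks whether the resulting schemes converge after shocks and vacuum have formed.

For the Lax–Friedrichs and Godunov schemes with bounded data, convergence follows from compensated compactness [8,9,14,15]. That theory starts from a uniform bound, which comes from the maximum principle for the Riemann invariants. Relaxation solvers violate this principle in a single time step (section 5.3).

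The closest results for schemes with a single entropy inequality are those of Berthelin [2] and of Bouchut and Lhébrard [4]. Both assume uniform bounds on the numerical solution, as does the recent strong convergence theorem of Wei and Shu for high-order approximations of scalar laws [20]. Tzavaras [19] and Gosse and Tzavaras [12] treat relaxation approximations of elastodynamics for uniformly hyperbolic stress laws, which excludes vacuum. Chalons and Coulombel [5] justify the Suliciu system for smooth solutions and construct its shock profiles. Other analyses lead to measure-valued limits [1,11]. To our knowledge, convergence to an entropy solution without assumed bounds was not known for any of the schemes studied here.

Our starting point is the splitting between acoustics and transport of Coquel et al. [7], as analyzed by Renac [17]. There, a Taylor expansion shows that the relaxed acoustic step dissipates energy, and the transport step is a convex combination. We keep the remainders of both arguments and show that they control the production of every weak entropy, whatever its sign. Three points need new arguments:

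- the entropy production at the contact wave, where the relaxed pressure is continuous but the true pressure is not;
- higher integrability in the presence of the projection;
- the local energy inequality, since the energy flux is only bounded in $L^1$.

The compactness theorem that we apply is due to Chen and Perepelitsa [6], following LeFloch and Westdickenberg [13]. The comparison of entropy Hessians comes from [8,9]. The two multipliers of section 4.2 come from [15] and [6,13].

Section 2 describes the equations, their entropies and the relaxation solver. The schemes are defined in section 3. Section 4 establishes their properties and ends with the main result, Theorem 2. Admissible parameters are given in section 5, and section 6 states the limits of the result.

## 2 One-dimensional model problem

### 2.1 Isentropic Euler equations

We consider
$$\partial_t\rho+\partial_xm=0,\qquad \partial_tm+\partial_x(\rho u^2+p)=0\qquad\text{in }\mathbb R\times(0,T),\tag{1}$$
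where $m=\rho u$ and $p=\kappa\rho^\gamma$ with $\gamma>1$. Set $\theta=(\gamma-1)/2$. After rescaling the density we may take $\kappa=\theta^2/\gamma$. The state $U=(\rho,m)$ belongs to $\Omega=\{\rho>0\}\cup\{(0,0)\}$. Quantities that carry a factor $\rho$ are zero at vacuum. We write
$$\tau=1/\rho,\qquad r=\rho^\theta,\qquad c=\theta r,\qquad z=\rho c,\qquad V=(\tau,u).$$
Thus $p'(\tau)=-z^2$ and $r'(\tau)=-z$, and $p$ is a constant multiple of $\rho r^2$. We also use
$$N=|u|+r,\qquad W=\rho N^3,\qquad Z=\rho(1+N)^2 .$$

The energy and its flux are $\eta_*=\rho u^2/2+p/(\gamma-1)$ and $q_*=u(\eta_*+p)$. The only assumption on the initial datum $U_0:\mathbb R\to\Omega$ is
$$\mathcal M_0=\int\rho_0\,dx<\infty,\qquad \mathcal E_0=\int\eta_*(U_0)\,dx<\infty .$$

**Definition 1.** A measurable function $U:\mathbb R\times(0,T)\to\Omega$ is a *finite-energy entropy solution* if its mass and energy are at most $\mathcal M_0$ and $\mathcal E_0$ for almost every $t$, if $W(U)\in L^1_{loc}(\mathbb R\times[0,T])$, and if
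$$\iint\big(\eta(U)\partial_t\varphi+q(U)\partial_x\varphi\big)\,dx\,dt+\int\eta(U_0)\varphi(\cdot,0)\,dx\ge0\tag{2}$$
for all nonnegative $\varphi\in C_c^\infty(\mathbb R\times[0,T))$ and for $(\eta,q)=\pm(\rho,m)$, $\pm(m,\rho u^2+p)$ and $(\eta_*,q_*)$.

### 2.2 Weak entropies

Let $\lambda=(3-\gamma)/(2\gamma-2)>-1/2$. Let $\omega$ and $\omega'$ be the probability measures on $(-1,1)$ with densities proportional to $(1-s^2)^\lambda$ and $(1-s^2)^{\lambda+1}$. For $\psi\in C^1(\mathbb R)$ with $\psi''\in L^\infty$, set
$$H=\int\psi(u+rs)\,d\omega,\qquad F=z\int s\,\psi(u+rs)\,d\omega=p\int\psi'(u+rs)\,d\omega' .$$
The weak entropy pair generated by $\psi$ is $\eta^\psi=\rho H$, $q^\psi=u\eta^\psi+F$ [15]. The choices $\psi=1$, $s$, $s^2/2$ give mass, momentum and energy. The function $H(\tau,u)$ is of class $C^2$, and
$$dF=H_u\,dp-H_\tau\,du,\qquad H_{uu}=\int\psi''d\omega,\qquad H_{\tau u}=-z\int s\,\psi''d\omega,\qquad H_{\tau\tau}=z^2H_{uu}.\tag{3}$$
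We put $k(V)=\int|\psi''(u+rs)|\,d\omega$. If $\psi$ is convex, then $H$ is convex in $V$ and $\eta^\psi$ is convex on $\Omega$.

The superscript $\sharp$ refers to $\psi=s|s|/2$. In this case $H^\sharp$ is odd and increasing in $u$. By homogeneity there is $c_0=c_0(\gamma)>0$ such that
$$|\eta^\sharp|\le\eta_*,\qquad uH^\sharp\ge0,\qquad |H^\sharp_u|\le N,\qquad F^\sharp\ge c_0\,pN,\qquad q^\sharp\ge c_0W .\tag{4}$$

**Theorem 1 (Chen and Perepelitsa [6, Sects. 5–7]).** *Let $(U_l)$ be a sequence of measurable $\Omega$-valued functions on $\mathbb R\times(0,T)$. Assume that $\rho_l^{\gamma+1}+W(U_l)$ is bounded in $L^1_{loc}$, and that $\partial_t\eta^\psi(U_l)+\partial_xq^\psi(U_l)$ is relatively compact in $H^{-1}_{loc}$ for each $\psi\in C_c^2(\mathbb R)$. Then a subsequence converges almost everywhere to an $\Omega$-valued function.*

In [6] this is applied to solutions of the Navier–Stokes equations, but the reduction of the Young measure uses only these two properties. Vacuum values may be replaced by $(1/l,0)$ without affecting the hypotheses.

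### 2.3 Relaxation approximation of the acoustic step

In the mass coordinate $y$, the acoustic part of (1) is replaced by the linear system
$$\partial_t\tau-\partial_yu=0,\qquad \partial_tu+\partial_y\Pi=0,\qquad \partial_t\Pi+a^2\partial_yu=0,$$
with $\Pi=p$ initially. In a Riemann problem the parameter $a$ takes values $a_L$ and $a_R$ on the two sides [3]. The intermediate states are $V_i^\star=(\tau_i^\star,u^\star)$ for $i=L,R$. With $\delta_i=u^\star-u_i$,
$$\Pi^\star=p_L-a_L\delta_L=p_R+a_R\delta_R,\qquad \tau_L^\star=\tau_L+\frac{\delta_L}{a_L},\qquad \tau_R^\star=\tau_R-\frac{\delta_R}{a_R}.\tag{5}$$
On a vacuum side we set $a_i=\delta_i=0$, so that $\Pi^\star=0$.

Fix $K\ge1$ and $\Lambda\ge1$. On each non-vacuum side we require
$$\tau_i^\star>0,\qquad K\max\{z(\tau_i),z(\tau_i^\star)\}\le a_i\le\Lambda\rho_i(c_i+|\delta_i|).\tag{6}$$
The lower bound is the subcharacteristic condition. Since $r'=-z$, it implies $|r_i^\star-r_i|\le|\delta_i|$.

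## 3 Lagrange-projection formulation

Let $0<h\le1$, $x_{j+1/2}=(j+\frac12)h$ and $C_j=(x_{j-1/2},x_{j+1/2})$. Let $U_j^0$ be the mean of $U_0$ on $C_j$ if $|j|\le h^{-2}$, and zero otherwise. At each time, only finitely many cells are then non-vacuum. We set $U_h=U_j^n$ on $C_j\times[t_n,t_{n+1})$, and we omit the index $n$ when possible. The time step $\Delta t=t_{n+1}-t_n$ may vary, and $\mu_j=h\rho_j$ is the mass of a cell.

The acoustic step gives values $(u^\star,\Pi^\star)$ at the interfaces, with $\Pi^\star=0$ next to a vacuum cell and $u^\star=0$ between two vacuum cells. It also gives a function $\tilde U$ that carries the mass $\mu_j$ on the moved cell
$$\tilde C_j=\big(x_{j-1/2}+\Delta t\,u^\star_{j-1/2},\ x_{j+1/2}+\Delta t\,u^\star_{j+1/2}\big).$$
The transport step is the projection
$$U_j^{n+1}=\frac1h\int_{C_j}\tilde U\,dx .$$

### 3.1 Explicit acoustic step

We solve (5)–(6) at each interface. Let $a_{j,\pm}$, $\delta_{j,\pm}$ and $V^\star_{j,\pm}$ be the quantities on the side of cell $j$ at $x_{j\pm1/2}$. We impose the CFL condition
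$$\Delta t\,\Big(1+\max_{\rho_j>0,\,\pm}\big(|u_j|+|\delta_{j,\pm}|+a_{j,\pm}\tau_j\big)\Big)\le\frac h4 .\tag{7}$$
Then $\nu_{j,\pm}=a_{j,\pm}\Delta t/\mu_j\le1/4$. The juxtaposed Riemann solutions define a function $\hat U$. On $\tilde C_j$ it takes the successive states $V^\star_{j,-}$, $V_j$, $V^\star_{j,+}$, with mass fractions $\nu_{j,-}$, $1-\nu_{j,-}-\nu_{j,+}$, $\nu_{j,+}$. We consider two schemes.

- **Scheme (G).** Here $\tilde U=\hat U$, and we require $K>1$. This is the HLLC scheme with wave speeds $u_L-a_L\tau_L$, $u^\star$ and $u_R+a_R\tau_R$.
- **Scheme (E).** Here $\tilde U$ is the mean of $\hat U$ on each $\tilde C_j$. This is the explicit Lagrange-projection scheme. We allow $K=1$, and we require in addition $a_{j,\pm}\ge\rho_j|\delta_{j,\pm}|/\Lambda$.

### 3.2 Implicit acoustic step

**Scheme (I).** Given $a_j>0$ in each non-vacuum cell, we solve the linear system
$$\begin{aligned}
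\mu_j(\tilde\tau_j-\tau_j)&=\Delta t\,(u^\star_{j+1/2}-u^\star_{j-1/2}),&\qquad \tilde\Pi_j-p_j&=-a_j^2(\tilde\tau_j-\tau_j),\\
\mu_j(\tilde u_j-u_j)&=-\Delta t\,(\Pi^\star_{j+1/2}-\Pi^\star_{j-1/2}),&\qquad \Pi^\star_{j\pm1/2}&=\tilde\Pi_j\mp a_j\delta_{j,\pm},
\end{aligned}\tag{8}$$
where now $\delta_{j,\pm}=u^\star_{j\pm1/2}-\tilde u_j$. The function $\tilde U$ has the state $\tilde V_j=(\tilde\tau_j,\tilde u_j)$ on $\tilde C_j$. This is the first-order scheme of [7,17] with a parameter that depends on the cell.

The system is square. With zero data it gives
$$\sum_j\mu_j\big(\tilde u_j^2+\tilde\Pi_j^2/a_j^2\big)+\Delta t\sum_{j,\pm}a_j\delta_{j,\pm}^2=0,$$
so it is uniquely solvable. Put $\delta_j=\max_\pm|\delta_{j,\pm}|$ and $\nu_j=a_j\Delta t/\mu_j$. The step is admissible if
$$\Delta t\,(1+\max|u^\star|)\le\frac h4,\qquad \nu_j\le\Lambda,\qquad \max\Big\{z_j,\ \tilde z_j,\ \frac{\rho_j\delta_j}\Lambda\Big\}\le a_j\le\Lambda\rho_j(c_j+\delta_j).\tag{9}$$
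The bound $\Lambda$ on the acoustic Courant number $\nu_j$ may be as large as we wish.

### 3.3 Common notation

In an explicit step we set $V_j^\flat=V_j$ and $\ell_{j,\pm}=|\delta_{j,\pm}|$. In an implicit step we set $V_j^\flat=\tilde V_j$, $a_{j,\pm}=a_j$ and $\ell_{j,\pm}=\delta_j$. In all cases,
$$\delta_{j,\pm}=u^\star_{j\pm1/2}-u_j^\flat,\qquad \delta_j=\max_\pm|\delta_{j,\pm}|,\qquad d_j=\sum_\pm a_{j,\pm}\delta_{j,\pm}^2 .$$
The quantities $a$, $\ell$, $\delta$ and $d$ are zero in vacuum cells. Constants $C$ depend only on $\gamma$, $K$, $\Lambda$, $\mathcal M_0$, $\mathcal E_0$ and $T$.

System (8) gives $a_j(\tilde\tau_j-\tau_j)=\nu_j(\delta_{j,+}-\delta_{j,-})$ and $\tilde u_j-u_j=\nu_j(\delta_{j,+}+\delta_{j,-})$. Hence all three schemes satisfy
$$a_{j,\pm}\ell_{j,\pm}^2\le d_j,\qquad a_{j,\pm}\le\Lambda\rho_j(c_j+\ell_{j,\pm}),\qquad |\Pi^\star_{j\pm1/2}-p_j|+|\Pi^\star_{j\pm1/2}-p_j^\flat|\le Ca_{j,\pm}\ell_{j,\pm}.\tag{10}$$
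For (E) and (I), $\tilde U$ has a constant state $\tilde V_j$ on $\tilde C_j$, whose length lies between $h/2$ and $3h/2$. Therefore
$$\tfrac23\rho_j\le\tilde\rho_j\le2\rho_j,\qquad |\tilde u_j-u_j|+|\tilde r_j-r_j|+|u^\star_{j\pm1/2}-u_j|\le C\delta_j,\qquad \rho_j(c_j+\delta_j)\delta_j^2\le Cd_j .\tag{11}$$

The *upwind cell* of $x_{j+1/2}$ is $j$ if $u^\star_{j+1/2}\ge0$, and $j+1$ otherwise. The *swept interval*, with end points $x_{j+1/2}$ and $x_{j+1/2}+\Delta t\,u^\star_{j+1/2}$, lies in the moved upwind cell.

## 4 Properties of the discrete schemes

We consider any finite sequence of admissible steps of types (G), (E) or (I) that ends at time $T$. Sums over $n$ run over these steps.

### 4.1 Entropy production

The first lemma uses the upper bound on $a$. It will control the contact wave.

**Lemma 1.** *At the interface $x_{j+1/2}$, let $\sigma=\max\{a_{j,+}\ell_{j,+},\,a_{j+1,-}\ell_{j+1,-}\}$. Let $r_-\le r_+$ be the values of $r$ at $V_j$ and $V_{j+1}$, or at $V_j^\flat$ and $V_{j+1}^\flat$. Let $z_+$ be the value of $z$ at $r_+$. Then*
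$$z_+(r_+-r_-)^2+\sigma(r_+-r_-)\le C(d_j+d_{j+1}).$$

*Proof.* We have $p=\kappa r^{\gamma/\theta}$ with $\gamma/\theta>1$. Together with (10), this gives
$$z_+(r_+-r_-)\le C(p_+-p_-)\le C\sigma .$$
Write $\sigma=a\ell$ on a side where the maximum is attained. If $\ell\ge r_+$, then $r_+-r_-\le\ell$. If $\ell<r_+$, then (10) and (11) give $a\le Cz_+$, so that $r_+-r_-\le C\ell$. In both cases the left-hand side is at most $Ca\ell^2$. ∎

Given $\psi$ and an interface with values $(u^\star,\Pi^\star)$, define
$$G(V)=F(V)+(\Pi^\star-p)H_u(V)-(u^\star-u)H_\tau(V),\qquad g(r)=G(r^{-1/\theta},u^\star).$$
By (3),
$$dG=(\Pi^\star-p)\,dH_u-(u^\star-u)\,dH_\tau,\qquad g'(r)=(\Pi^\star-p)\int s\,\psi''(u^\star+rs)\,d\omega .\tag{12}$$
Next to a vacuum cell we have $\Pi^\star=0$, and $g$ extends continuously by $g(0)=0$. With $i$ the upwind cell, the numerical entropy flux is
$$Q_{j+1/2}=g_{j+1/2}(r_i^\flat)+\frac1{\Delta t}\int_{x_{j+1/2}}^{x_{j+1/2}+\Delta t\,u^\star_{j+1/2}}\eta^\psi(\tilde U)\,dx .\tag{13}$$

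**Lemma 2.** *There are numbers $P_j$ and $J_j$, linear in $\psi$, such that*
$$h\big(\eta^\psi(U_j^{n+1})-\eta^\psi(U_j^n)\big)+\Delta t\,(Q_{j+1/2}-Q_{j-1/2})=\Delta t\,P_j-J_j .\tag{14}$$
*They vanish if $\psi$ is affine, and $J_j\ge0$ if $\psi$ is convex. Let $J_j^*$ be the value of $J_j$ for $\psi=s^2/2$. If $|\psi''|\le1$, then*
$$|P_j|\le C(d_{j-1}+d_j+d_{j+1}),\qquad |J_j|\le J_j^* .$$
*The total mass is constant, the total energy is nonincreasing, and*
$$\sum_{n,j}\big(\Delta t\,d_j+J_j^*\big)\le C .\tag{15}$$

*Proof.* Let $B(V'|V)=H(V')-H(V)-\nabla H(V)\cdot(V'-V)$. Take a non-vacuum cell, drop its index, and use the subscripts $\pm$ for its two interfaces. For every $V$,
$$G_+(V)-G_-(V)=H_u(V)\,(\Pi^\star_+-\Pi^\star_-)-H_\tau(V)\,(u^\star_+-u^\star_-).$$

In an explicit step, the acoustic waves change the entropy of the cell by $\Delta t\sum_\pm a_\pm\big(H(V_\pm^\star)-H(V)\big)$. By (5) this equals
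$$-\Delta t\,(G_+-G_-)(V)+\Delta t\sum_\pm a_\pm B(V^\star_\pm|V).$$
In an implicit step, (8) shows that the change is $-\Delta t\,(G_+-G_-)(\tilde V)-\mu B(V|\tilde V)$. In all cases we obtain
$$\int_{\tilde C_j}\eta^\psi(\tilde U)\,dx-h\eta^\psi(U_j)+\Delta t\,\big(g_+(r^\flat)-g_-(r^\flat)\big)=\Delta t\,P^w-J' .\tag{16}$$
Here, with $L_\pm=\pm\big(g_\pm(r^\flat)-G_\pm(V^\flat)\big)$,
$$P^w=\sum_\pm\big(L_\pm+a_\pm B(V_\pm^\star|V)\big)\quad\text{for (G) and (E)},\qquad P^w=L_++L_-\quad\text{for (I)}.$$
The term $J'$ equals $0$ for (G), $\int_{\tilde C_j}(\eta^\psi(\hat U)-\eta^\psi(\tilde U))\,dx$ for (E), and $\mu B(V|\tilde V)$ for (I). In a vacuum cell, (16) holds with $P^w=J'=0$.

At each interface we now replace the two values of $g$ by the upwind one. This adds the contact term
$$P^c_{j+1/2}=g_{j+1/2}(r^\flat_{j+1})-g_{j+1/2}(r_j^\flat)$$
to the balance of the cell that is not upwind. The projection adds the Jensen defect $J''=\int_{C_j}\eta^\psi(\tilde U)\,dx-h\eta^\psi(U_j^{n+1})$. This proves (14), where $J_j=J'+J''$ and $P_j$ is the sum of $P^w$ and at most two contact terms.

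Both $J'$ and $J''$ are nonnegative for convex $\psi$. Applying this to $s^2/2\pm\psi$ gives $|J_j|\le J_j^*$.

By (12),
$$L_\pm=\pm\delta_\pm\int_0^1\big((\Pi^\star_\pm-p^\flat)H_{uu}-(1-t)\delta_\pm H_{\tau u}\big)(\tau^\flat,u^\flat+t\delta_\pm)\,dt .$$
We use (3), (10), (12) and the subcharacteristic condition. With the notation of Lemma 1 for the states $V^\flat$, we find
$$\begin{aligned}
|L_\pm|&\le Ca_\pm\ell_\pm|\delta_\pm|\int_0^1k(\tau^\flat,u^\flat+t\delta_\pm)\,dt,\\
a_\pm|B(V_\pm^\star|V)|&\le4a_\pm\delta_\pm^2\int_0^1k\big(V+t(V^\star_\pm-V)\big)\,dt,\\
|P^c|&\le C\sigma\int_{r_-}^{r_+}k(r^{-1/\theta},u^\star)\,dr .
\end{aligned}\tag{17}$$
If $|\psi''|\le1$, then $k\le1$, and Lemma 1 gives the bound on $P_j$. If $\psi$ is affine, then $k=0$.

Finally take $\psi=s^2/2$. Then $P^c=0$ and $L_\pm=\pm(\Pi_\pm^\star-p^\flat)\delta_\pm$. In an explicit step, Taylor's formula and (6) give
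$$L_\pm+a_\pm B(V^\star_\pm|V)\le-\tfrac12(1-K^{-2})\,a_\pm\delta_\pm^2 .\tag{18}$$
For (E), the kinetic energy lost in the averaging gives in addition
$$J'\ge\tfrac12\mu(1-\nu_+-\nu_-)\sum_\pm\nu_\pm\delta_\pm^2\ge\tfrac14\Delta t\,d_j .$$
For (I), $\delta_+-\delta_-$ has the sign of $\tilde\tau-\tau$. By (8) and (9), $\tilde\Pi-\tilde p$ has the opposite sign or vanishes. Hence
$$L_++L_-=-d_j+(\tilde\Pi-\tilde p)(\delta_+-\delta_-)\le-d_j .\tag{19}$$
In each case the right-hand side of (14) is at most $-(\Delta t\,d_j+J_j^*)/C$. The initial discrete energy is at most $\mathcal E_0$ by Jensen's inequality. Summing over $j$ and $n$ gives (15). ∎

We next truncate the energy. Let $\psi_R(0)=\psi_R'(0)=0$ and $\psi_R''=\mathbf 1_{\{|s|<R\}}$. The production of this entropy may have the wrong sign, but it is small for most values of $R$.

**Lemma 3.** *Let $\mathcal B_h(R)=\sum_{n,j}\Delta t\max(P_j,0)$, where $P_j$ is computed with $\psi_R$. Then*
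$$\int_0^\infty\mathcal B_h(R)\,\frac{dR}R\le C .$$

*Proof.* Let $k_R$ be the function $k$ associated with $\psi_R$. For any state and any $S\ge N$,
$$\int_0^Sk_R(V)\,\frac{dR}R=\int\log\frac S{|u+rs|}\,d\omega\le C+\log\frac SN .\tag{20}$$
To check the inequality, normalize $N=1$. If $r\le1/3$, then $|u+rs|\ge1/3$. Otherwise $|u+rs|\ge|s+u/r|/3$, and the density of $\omega$ belongs to $L^\beta$ for some $\beta>1$.

Split $P^w$ into groups: the two left-hand sides of (18) in an explicit step, and the left-hand side of (19) in an implicit step. Let $(a,\ell)$ be the values of $(a_\pm,\ell_\pm)$ for one group, and let $S=N^\flat+2\ell$.

Every state that enters this group has velocity $u^\flat+t\delta_\pm$ with $0\le t\le1$, and satisfies $|r-r^\flat|\le\ell$. Hence $N\le S\le N+4\ell$ for all these states. For $R>S$ the group therefore takes the same value as for the energy, and this value is nonpositive.

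For $R\le S$ we use (17) and (20). Each term of the group contributes to the integral in $dR/R$ at most
$$Ca\ell|\delta_\pm|\int_0^1\Big(1+\log\Big(1+\frac{4\ell}{|u^\flat+t\delta_\pm|}\Big)\Big)dt\le Ca\ell|\delta_\pm|\Big(1+\log\frac\ell{|\delta_\pm|}\Big)\le Ca\ell^2 .$$

For a contact term take $S=|u^\star|+r_+$. The term vanishes for $R>S$, by (12). Its contribution is thus at most
$$C\sigma\int_{r_-}^{r_+}\Big(1+\log\frac{r_+}r\Big)dr\le2C\sigma(r_+-r_-).$$
We conclude with (10), Lemma 1 and (15). ∎

### 4.2 Higher integrability

**Lemma 4.** *Let $i$ be the upwind cell of $x_{j+1/2}$. Set $v=\max(u_i,0)$ if $i=j$, and $v=\max(-u_i,0)$ if $i=j+1$. Let $\Phi\,\Delta t$ be the mass of $\tilde U$ in the swept interval. Then*
$$\Phi\le C(\rho_i|u_i|+a_{i,+}+a_{i,-}),\qquad Q^\sharp_{j+1/2}\ge C^{-1}\rho_i(r_i+v)^3-Cd_i .\tag{21}$$
*If $\psi'$ and $\psi''$ are bounded, then also $|Q_{j+1/2}|\le C_\psi(Z_i+d_i)$.*

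*Proof.* By reflection we may assume that $i=j$, so $u^\star\ge0$. All terms vanish if $\rho_j=0$. Otherwise we drop the index $j$.

*Schemes (E) and (I).* Here $\Phi=\tilde\rho u^\star$ and
$$Q=F(\tau^\flat,u^\star)+(\Pi^\star-p^\flat)H_u(\tau^\flat,u^\star)+\tilde\rho u^\star H(\tilde V).$$
The bound on $\Phi$ follows from (11) and the lower bound on $a$. By (10) and (11),
$$\big|Q^\sharp-F^\sharp(V)-\tilde\rho\,uH^\sharp(V)\big|\le C\rho\,\delta_j(N+\delta_j)^2 .$$
By (4), $F^\sharp(V)+\tilde\rho\,uH^\sharp(V)\ge\frac23c_0W$. Young's inequality then gives $Q^\sharp\ge C^{-1}W-C\rho\delta_j^3$, and $\rho\delta_j^3\le Cd_j$. If $\psi'$ is bounded, then
$$|Q|\le C_\psi\,\rho(1+N+\delta_j)^2\le C_\psi(Z+d_j).$$

*Scheme (G).* Write $a=a_{j,+}$ and $\delta=\delta_{j,+}$. The left wave has speed $u-a\tau=u^\star-a\tau^\star$.

If this speed is nonnegative, then $\Phi=\rho u$ and
$$Q=q^\psi(U)+L_++aB(V^\star|V).$$
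All the claims follow from (4) and (17).

If the speed is negative, the swept interval carries the state $V^\star$. Then $\Phi=\rho^\star u^\star\le a$ and $\rho v\le a$. By (6), $u^\star+v\le C(r+|\delta|)$. By (4),
$$Q^\sharp\ge g(r)\ge(c_0p-a|\delta|)(u^\star+r).$$
Choose a constant $\varepsilon>0$ such that $|\delta|\le\varepsilon r$ implies $a|\delta|\le c_0p/2$.

- If $|\delta|\le\varepsilon r$, then $Q^\sharp\ge c_0pr/2$ and $v\le Cr$.
- If $|\delta|>\varepsilon r$, then $Q^\sharp\ge-Ca\delta^2$ and $\rho(r+v)^3\le Ca\delta^2$.

This proves (21). If $\psi'$ is bounded, then $|Q|\le C_\psi\big(p+a(1+N+|\delta|)\big)$. The last product is at most $2a\delta^2$ when $|\delta|\ge1+N$, and at most $CZ$ otherwise. ∎

**Lemma 5.** *The numerical solution satisfies*
$$\sup_j\sum_n\Delta t\,W(U_j^n)\le C,\qquad \int_0^T\!\!\int_{\mathbb R}\rho_h^{\gamma+1}\,dx\,dt\le C .$$

*Proof.* *The first bound.* Sum (14) for $\psi=s|s|/2$ over all steps and over the cells to the left of $x_{j+1/2}$. By (4) and Lemma 2,
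$$\sum_n\Delta t\,Q^\sharp_{j+1/2}\le C .$$
By (21) and (15), the quantity $Y_{j+1/2}=\rho_i(r_i+v)^3$ of Lemma 4 therefore satisfies $\sum_n\Delta t\,Y_{j+1/2}\le C$.

Consider a non-vacuum cell $j$ and the interface towards which $u_j$ points, choosing the right one if $u_j=0$. If $j$ is the upwind cell there, then $W_j$ equals the corresponding $Y$.

Otherwise let $i$ be the upwind neighbor. Then $u^\star$ is zero or points into cell $j$, so $|u_j|\le|u^\star-u_j|$. This gives $\rho_j|u_j|^3\le Cd_j$. For (E) and (I) this follows from (11). For (G) the wave is compressive, and $\tau^\star>0$ implies $a\ge\rho_j|\delta|$. Distinguishing $r_j\le2r_i$ from $r_j>2r_i$, Lemma 1 also gives
$$\rho_jr_j^3\le C(\rho_ir_i^3+d_i+d_j).$$
In all cases,
$$W_j\le C\big(Y_{j-1/2}+Y_{j+1/2}+d_{j-1}+d_j+d_{j+1}\big),$$
which proves the first bound.

*The second bound.* Regard the velocity as a function of the mass coordinate $y=\int_{-\infty}^x\rho$, and set $I^n=\int y\,u^n(y)\,dy$. The mass and energy bounds give $|I^n|\le C$. Put
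$$b_j=\sum_{|l-j|\le1}\big(\rho_l|u_l|+a_{l,+}+a_{l,-}\big),\qquad \bar\mu_j=\mu_{j-1}+\mu_j+\mu_{j+1}.$$

During the acoustic step, cell $j$ keeps its mass interval, whose midpoint we call $y_j$. Its momentum changes by $-\Delta t(\Pi^\star_{j+1/2}-\Pi^\star_{j-1/2})$. Replacing $y$ by $y_j$ causes no error for (E) and (I). For (G) the error is at most $\mu_j\Delta t\sum_\pm a_{j,\pm}|\delta_{j,\pm}|$. Summing by parts and using (10), we find that $I$ changes by
$$\Delta t\sum_j\mu_jp_j+O\Big(\sum_j\mu_j\,\Delta t\,(b_jd_j)^{1/2}\Big).$$

The projection replaces $\tilde u(y)$ by its mean $u_j^{n+1}$ on the new mass interval of cell $j$. This interval has length at most $\bar\mu_j$. On it, $\tilde u$ is constant outside a set $A_j$, which consists of the incoming swept masses and, for (G), of the states $V^\star_{j,\pm}$. By (21), $|A_j|\le C\Delta t\,b_j$. Since $\tilde u-u_j^{n+1}$ has zero mean on the interval,
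$$\int|\tilde u-u_j^{n+1}|\,dy\le2\int_{A_j}|\tilde u-u_j^{n+1}|\,dy\le C(\Delta t\,b_jJ_j^*)^{1/2}.$$
Here we used that $J_j^*$ bounds the kinetic energy lost in the projection. The projection thus changes $I$ by at most $C\sum_j\bar\mu_j(\Delta t\,b_jJ_j^*)^{1/2}$.

Let $X=\iint\rho_h^{\gamma+1}$, which is finite for fixed $h$. The Cauchy–Schwarz inequality and (15) give
$$X\le C+C\Big(\sum_{n,j}\Delta t\,\bar\mu_j^2\,b_j\Big)^{1/2}.$$
The mass and energy bounds give $h\rho_l(1+N_l)\le C$. By (10), $a_{l,\pm}\le d_l$ if $\ell_{l,\pm}\ge1$, and $a_{l,\pm}\le\Lambda\rho_l(c_l+1)$ otherwise. Hence
$$b_j\le C/h+2(d_{j-1}+d_j+d_{j+1}).$$
The last sum is therefore at most $C\big(1+\iint\rho_h^2\big)\le C(1+X)$. So $X\le C+C(1+X)^{1/2}$, and $X\le C$. ∎

### 4.3 Convergence

We regard cell quantities as piecewise constant functions of $(x,t)$. Below, $\mathcal O=(-R_0,R_0)\times(0,T)$, where $R_0>0$ is arbitrary. We have
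$$Z\le2\rho+2\rho^{1/3}W^{2/3}.\tag{22}$$
By Lemma 5, $Z$ is therefore bounded in $L^{\beta_0}(\mathcal O)$, where $\beta_0=3\gamma/(2\gamma+1)\in(1,\min(\gamma,2))$. By (15), $\|d\|_{L^1}\le Ch$.

**Lemma 6.** *If $\psi'$ and $\psi''$ are bounded, then $e_j^\pm=Q_{j\pm1/2}-q^\psi(U_j)$ tends to zero in $L^1(\mathcal O)$ as $h\to0$.*

*Proof.* By Lemma 4,
$$|e_j^\pm|\le C_\psi(Z_j+Z_{j\pm1}+d_j+d_{j\pm1}).\tag{23}$$
The family $e^\pm$ is thus uniformly integrable, and it suffices to prove convergence in measure. By Chebyshev's inequality, this reduces to the following claim. Along any sequence of interfaces for which $\rho$ and $W$ stay bounded and $d\to0$ in both adjacent cells, the two errors tend to zero.

We may argue along subsequences. If both densities tend to zero, the claim follows from (22) and (23). Otherwise the larger density stays away from zero. By Lemma 1 the difference of the two densities tends to zero, so both stay away from zero.

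The two velocities are then bounded. Since $a\ge z$, we have $\delta_j\to0$ and $\delta_{j+1}\to0$. Consequently, all the states that enter (13) have the same limit $V$ as $V_j$ and $V_{j+1}$. Moreover, $(u^\star,\Pi^\star)$ tends to $(u,p)$. The flux (13) therefore tends to $F(V)+\rho uH(V)=q^\psi(U)$. ∎

**Theorem 2 (Convergence).** *Let $\gamma>1$ and $T>0$, and let $U_0$ have finite mass and energy. Fix $K$ and $\Lambda$. For a sequence $h\to0$, let $U_h$ be computed up to time $T$ by admissible steps of types (G), (E) or (I), in any order. Then a subsequence converges almost everywhere, and in $L^1_{loc}(\mathbb R\times[0,T])$, to a finite-energy entropy solution $U$ of (1). Along this subsequence, $\eta_*(U_h)\to\eta_*(U)$ in $L^1_{loc}(\mathbb R\times[0,T])$.*

*Proof.* Let $\psi'$ and $\psi''$ be bounded. Let $\bar\eta$ be the piecewise linear interpolant in time of the values $\eta^\psi(U_j^n)$. Let $\bar Q$ be the piecewise linear interpolant in space of the values $Q_{j+1/2}$, constant on each time step. Then (14) reads
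$$\partial_t\bar\eta+\partial_x\bar Q=\mathcal R_h,\qquad \mathcal R_h=\frac{\Delta t\,P_j-J_j}{h\,\Delta t}\quad\text{on }C_j\times(t_n,t_{n+1}).\tag{24}$$
By Lemma 2, $\|\mathcal R_h\|_{L^1}\le C_\psi$. By Lemma 6, $\bar Q-q^\psi(U_h)\to0$ in $L^1(\mathcal O)$. Since $\Delta t\le h$, (14) also gives
$$|\bar\eta-\eta^\psi(U_h)|\le h|\mathcal R_h|+|e^+|+|e^-|.$$
So $\bar\eta-\eta^\psi(U_h)\to0$ in $L^1(\mathcal O)$ as well.

*Compactness.* Let $\psi\in C_c^2(\mathbb R)$ and $1<\beta<\beta_0$. Since $|\eta^\psi|\le C_\psi\rho$ and $\rho_h$ is bounded in $L^\infty(0,T;L^\gamma)$, we have $\bar\eta-\eta^\psi(U_h)\to0$ in $L^\beta(\mathcal O)$.

The function $\bar Q-q^\psi(U_h)$ is affine in $x$ on each cell, with end values $e_j^\pm$. Using (23), split each end value into two parts of the same sign. The first is bounded by $C_\psi(Z_j+Z_{j\pm1})$, and the second by $C_\psi(d_j+d_{j\pm1})$. This gives a decomposition
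$$\bar Q-q^\psi(U_h)=f_1+f_2 .$$
Here $f_1\to0$ in $L^\beta(\mathcal O)$ by interpolation. By (15), $\partial_xf_2$ is a bounded sequence of measures.

Bounded sets of measures are relatively compact in $W^{-1,\beta}_{loc}$, because $\beta<2$. By (24), $\partial_t\eta^\psi(U_h)+\partial_xq^\psi(U_h)$ is therefore relatively compact in $W_{loc}^{-1,\beta}$.

Next, write $u+\theta rs=(u+rs)+(\theta-1)rs$ in the formula for $q^\psi$. This gives $|q^\psi|\le C_\psi\rho$ if $\gamma\le3$, since $\omega$ then has a bounded density. For $\gamma>3$ it gives $|q^\psi|\le C_\psi\rho(1+r)$. By Lemma 5, $\eta^\psi(U_h)$ and $q^\psi(U_h)$ are thus bounded in $L^{\beta_1}(\mathcal O)$ for some $\beta_1>2$. One may take $\beta_1=\gamma+1$ for $\gamma\le3$, and $\beta_1=(3\gamma-1)/(\gamma+1)$ for $\gamma>3$.

A sequence that is relatively compact in $W^{-1,\beta}_{loc}$ and bounded in $W_{loc}^{-1,\beta_1}$ is relatively compact in $H^{-1}_{loc}$ [8,16]. Theorem 1 now gives a subsequence with $U_h\to U$ almost everywhere.

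*The conservation laws.* Fatou's lemma gives the bounds required in Definition 1. Let $f$ be continuous on $\{\rho>0\}$ with $|f|\le CZ$. Then $f(U_h)\to f(U)$ in $L^1(\mathcal O)$. On the set where $\rho>0$, this follows from uniform integrability. On the set where $\rho=0$, it follows from (22) and Hölder's inequality.

This applies to $U$ itself, to $\eta_*$, and to $\eta^\psi$ and $q^\psi$ whenever $\psi'$ is bounded. For $\psi=1$ and $\psi=s$ we have $\mathcal R_h=0$. Also $U_h(\cdot,0)\to U_0$ in $L^1$. Passing to the limit in (24) gives (2) for mass and momentum.

*The energy inequality.* By Lemma 3 and Fatou's lemma, along the chosen subsequence,
$$\int_1^\infty\liminf_{h\to0}\mathcal B_h(R)\,\frac{dR}R<\infty .$$
Hence there are $R_l\to\infty$ such that $\varepsilon_l=\liminf_{h\to0}\mathcal B_h(R_l)$ tends to zero.

Test (24) for $\psi=\psi_{R_l}$ with $\varphi\ge0$, and use $J_j\ge0$. The initial term converges, because $|\eta^{\psi_R}|\le R(|m|+\rho+\rho^\gamma)$ and the initial densities converge in $L^\gamma$. Letting $h\to0$, we obtain
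$$\iint\big(\eta^{\psi}(U)\partial_t\varphi+q^{\psi}(U)\partial_x\varphi\big)\,dx\,dt+\int\eta^{\psi}(U_0)\varphi(\cdot,0)\,dx\ge-\varepsilon_l\|\varphi\|_\infty,\qquad\psi=\psi_{R_l}.$$
We have $0\le\eta^{\psi_R}\le\eta_*$ and $|q^{\psi_R}|\le CW$. As $R\to\infty$, these functions converge pointwise to $\eta_*$ and $q_*$. Dominated convergence gives (2) for the energy. ∎

## 5 Admissible parameters

### 5.1 The two-shock solver

Let $\alpha=(\gamma+1)/2$, and choose
$$a_i=K\rho_i(c_i+\alpha|\delta_i|).\tag{25}$$
For $K=1$ this is the impedance of Dukowicz [10]. The function $u^\star\mapsto p_L-a_L\delta_L-p_R-a_R\delta_R$ is piecewise quadratic and decreases from $+\infty$ to $-\infty$. So (5) has a unique solution, given in closed form.

We check (6) as in [3]. We have $|\tau_i^\star-\tau_i|\le\tau_i/\alpha<\tau_i$. Since $z$ is proportional to $\tau^{-\alpha}$, only compressions need attention. With $\xi=|\delta_i|/c_i$,
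$$\frac{z(\tau_i^\star)}{z(\tau_i)}\le\Big(\frac{1+\alpha\xi}{1+(\alpha-1)\xi}\Big)^{\alpha}\le1+\alpha\xi,$$
because $t\mapsto t^{-1}\log(1+t\xi)$ is nonincreasing. Thus (25) is admissible with $\Lambda=K\alpha$, for (E) if $K\ge1$ and for (G) if $K>1$. For (G) one may also take $a_i=K\rho_ic_i$ in expansions.

### 5.2 Time steps

Explicit steps with equality in (7) reach any time $T$, the last step being shortened. Indeed, fix $h$. Since $\rho_j\le\mathcal M_0/h$, the sound speed is bounded by a constant $c_h$. By (5) and $p_i\le a_ic_i$,
$$|u^\star|\le\max_j|u_j|+c_h .$$
The new velocities are convex combinations of the $u_j$ and the $u^\star$. Hence the speeds in (7) are $O(1+n)$ after $n$ steps, and the sum of the time steps diverges.

For an implicit step one may take $a_j=2^\alpha z_j$. The first condition in (9) gives $\tilde\tau_j\ge\tau_j/2$, so the subcharacteristic condition then holds. The remaining conditions ask that $c_j\Delta t/h$ and $\delta_j/c_j$ stay below fixed but arbitrary constants.

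This yields a linearly implicit method with large time steps. Try an implicit step with $\Delta t\ge h^2$, accept it if (9) holds, and take an explicit step otherwise. Only finitely many implicit steps are accepted before time $T$. The computation therefore always reaches $T$, and Theorem 2 applies.

### 5.3 Failure of the invariant regions

Take a constant state $(\tau,u)$ in the cells $-j_0\le j\le0$, with $j_0\ge1$, and vacuum elsewhere. Use the solver (25). At $x_{1/2}$ we have $a\delta=p$, so $\delta>0$. Choose $u=-\delta$, which gives $u^\star_{1/2}=0$.

After one step of (G) or (E), cell $0$ has the state $(\tau+\nu\delta/a,\ u+\nu\delta)$ for some $\nu\in(0,1)$. By convexity of $r(\tau)$, the Riemann invariant $u+r$ has increased by at least
$$\nu\delta\,(1-z/a)>0 .$$
It thus exceeds its initial maximum $w$. In particular, the entropy inequality fails for the convex function $\psi=\max(s-w,0)^2$.

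## 6 Concluding remarks

For the schemes considered here, the dissipation of energy alone implies strong convergence to an entropy solution. This holds for all $\gamma>1$ and all data of finite mass and energy, with vacuum allowed.

The convergence is along subsequences, and we make no claim about uniqueness or rates. The upper bound on $a$ in (6) and (9) is used in Lemma 1 and in section 4.2. It is not guaranteed by the single parameter for the whole grid used in [17]. Near vacuum, it may also fail for the explicit wave speeds of [3]. These two choices are not covered by Theorem 2. Neither are unbounded acoustic Courant numbers or higher-order discretizations.

## References

1. Arun, K.R., Krishnamurthy, A.: A semi-implicit finite volume scheme for dissipative measure-valued solutions to the barotropic Euler system. arXiv:2306.10740 (2023)
2. Berthelin, F.: Convergence of flux vector splitting schemes with single entropy inequality for hyperbolic systems of conservation laws. Numer. Math. 99, 585–604 (2005)
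3. Bouchut, F.: Nonlinear Stability of Finite Volume Methods for Hyperbolic Conservation Laws and Well-Balanced Schemes for Sources. Birkhäuser, Basel (2004)
4. Bouchut, F., Lhébrard, X.: Convergence of the kinetic hydrostatic reconstruction scheme for the Saint Venant system with topography. Math. Comp. 90, 1119–1153 (2021)
5. Chalons, C., Coulombel, J.-F.: Relaxation approximation of the Euler equations. J. Math. Anal. Appl. 348, 872–893 (2008)
6. Chen, G.-Q., Perepelitsa, M.: Vanishing viscosity limit of the Navier–Stokes equations to the Euler equations for compressible fluid flow. Comm. Pure Appl. Math. 63, 1469–1504 (2010)
7. Coquel, F., Nguyen, Q.L., Postel, M., Tran, Q.H.: Entropy-satisfying relaxation method with large time-steps for Euler IBVPs. Math. Comp. 79, 1493–1533 (2010)
8. Ding, X., Chen, G.-Q., Luo, P.: Convergence of the fractional step Lax–Friedrichs scheme and Godunov scheme for the isentropic system of gas dynamics. Comm. Math. Phys. 121, 63–84 (1989)
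9. DiPerna, R.J.: Convergence of the viscosity method for isentropic gas dynamics. Comm. Math. Phys. 91, 1–30 (1983)
10. Dukowicz, J.K.: A general, non-iterative Riemann solver for Godunov's method. J. Comput. Phys. 61, 119–137 (1985)
11. Feireisl, E., Lukáčová-Medvid'ová, M., Mizerová, H.: Convergence of finite volume schemes for the Euler equations via dissipative measure-valued solutions. Found. Comput. Math. 20, 923–966 (2020)
12. Gosse, L., Tzavaras, A.E.: Convergence of relaxation schemes to the equations of elastodynamics. Math. Comp. 70, 555–577 (2001)
13. LeFloch, P.G., Westdickenberg, M.: Finite energy solutions to the isentropic Euler equations with geometric effects. J. Math. Pures Appl. 88, 389–429 (2007)
14. Lions, P.-L., Perthame, B., Souganidis, P.E.: Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates. Comm. Pure Appl. Math. 49, 599–638 (1996)
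15. Lions, P.-L., Perthame, B., Tadmor, E.: Kinetic formulation of the isentropic gas dynamics and p-systems. Comm. Math. Phys. 163, 415–431 (1994)
16. Murat, F.: L'injection du cône positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$. J. Math. Pures Appl. 60, 309–322 (1981)
17. Renac, F.: A robust high-order Lagrange-projection like scheme with large time steps for the isentropic Euler equations. arXiv:1602.01598 (2016)
18. Toro, E.F., Spruce, M., Speares, W.: Restoration of the contact surface in the HLL-Riemann solver. Shock Waves 4, 25–34 (1994)
19. Tzavaras, A.E.: Materials with internal variables and relaxation to conservation laws. Arch. Ration. Mech. Anal. 146, 129–155 (1999)
20. Wei, Y., Shu, C.-W.: A class of high-order discontinuous-Galerkin methods satisfying infinitely many entropy conditions with provable error estimates and strong convergence for general nonlinear conservation laws. arXiv:2609.04687 (2026)
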